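# $V$-Filtration, Monodromy Weights, and Hodge Norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** A theorem of Budur and Saito describes the filtration $V$ on the lowest Hodge piece of the graph embedding of $\mathcal O_X$ by the convergence of integrals. We extend it to all sections of the graph embedding of any polarized Hodge module by any holomorphic map. The polarization, tested against a Gaussian with parameter $\lambda$, determines a canonical positive norm on the sections over a ball. We prove that the squared norm of a section of order $\alpha$ for $V$ and of monodromy weight $\ell$ has the exact order of growth $\lambda^{-\alpha}(\log\lambda)^{\ell}$.

## Introduction

Let $X$ be an open subset of $\mathbb C^n$, and $f:X\to\mathbb C^r$ a holomorphic map. Let $(M,F)$ be the filtered left $\mathcal D_X$-module underlying a polarized Hodge module with strict support [21], [22]. The basic example is $M=\mathcal O_X$. We write $M_f=M\otimes\mathbb C[\partial_{t_1},\dots,\partial_{t_r}]$ for its direct image by the graph embedding into $Y=X\times\mathbb C^r$. We shift $F$ so that $F_{-1}M=0$, and put $F_kM_f=\sum_bF_{k-|b|}M\otimes\partial_t^b$.

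Fix $a\in\mathbb N^r\setminus\{0\}$, and put $s=\sum_ia_i\partial_{t_i}t_i$. Let $V$ be the corresponding decreasing filtration on $M_f$, for which $N=s-\alpha$ is nilpotent on $\mathrm{Gr}_V^\alpha M_f$. For $a=(1,\dots,1)$ this is the filtration of M. Kashiwara [13] and B. Malgrange [16]. The other weights are due to C. Sabbah [18]. Let $W$ be the monodromy filtration of $N$ centered at $0$, and let $V^\alpha_\ell\subset V^\alpha M_f$ be the inverse image of $W_\ell\mathrm{Gr}_V^\alpha M_f$.

For $M=\mathcal O_X$ and $r=a_1=1$, N. Budur and M. Saito [2] proved that $g\otimes1\in V^\alpha M_f$ if and only if $|g|^2|f|^{-2\beta}$ is locally integrable for all $\beta<\alpha$. Equivalently, the local integrals of $|g|^2e^{-\lambda|f|^2}$ are $O(\lambda^{-\beta})$ for all $\beta<\alpha$. We extend this to every section of $M_f$.

The polarization gives a Hermitian pairing $S$ on $M_f$ with values in the distributions on $Y$, see (2.3). For $M=\mathcal O_X$ it is
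$$\langle S(g\otimes\partial_t^b,\,g'\otimes\partial_t^{b'}),\phi\rangle=(-1)^{|b|+|b'|}\int_Xg\,\overline{g'}\,(\partial_t^b\bar\partial_t^{b'}\phi)(x,f(x)).$$
Let $B=\{|x-x_0|<R\}$ be a ball with $\bar B\subset X$. Put $\delta=R^2-|x-x_0|^2$ on $B$, and $\delta=0$ outside. Let $A_k$ be the space of sections of $F_kM_f$ over $B$ which extend to a neighborhood of $\bar B$. For an integer $\nu>2k$ and $\lambda\ge1$, define a Hermitian form on $A_k$ by
$$Q_\lambda(u,v)=\langle S(u,v),w\rangle,\qquad w=\delta^\nu\exp\bigl(-\textstyle\sum_i\lambda^{a_i}|t_i|^2\bigr).$$

This form is indefinite in general. A *Hodge norm* for it is a pre-Hilbert norm on $A_k$ such that
$$Q_\lambda(u,v)=\textstyle\sum_j(-1)^j(u_j,v_j),$$
where $u_j$ is the component of $u$ in the orthogonal complement of $A_{j-1}$ in the completion of $A_j$. There is at most one Hodge norm, and it is computed from $Q_\lambda$ by successive orthogonalization, see (1.1). It exists by Theorem (0.3) below, and we denote it by $\|\cdot\|_\lambda$.

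**0.1. Theorem.** *Let $u$ be a section of $F_kM_f$ near $\bar B$. Let $\nu>2k$, $\alpha\in\mathbb Q$ and $\ell\in\mathbb Z$.*

(i) *If $u\in V^\alpha_\ell$ near $\bar B$, then $\lambda^\alpha(\log\lambda)^{-\ell}\|u\|_\lambda^2$ is bounded as $\lambda\to\infty$. It converges if $\nu$ is sufficiently large.*

(ii) *If $\liminf_{\lambda\to\infty}\lambda^\alpha(\log\lambda)^{-\ell}\|u\|_\lambda^2=0$, then $u\in V^\alpha_{\ell-1}$ on $B$.*

The following local form is an immediate consequence. It applies in charts to complex manifolds and to smooth algebraic varieties.

**0.2. Corollary.** *Let $u$ be a germ of $F_kM_f$ at $x_0$, let $\alpha\in\mathbb Q$, and let $R$ be sufficiently small. If $u\in V^\alpha_\ell\setminus V^\alpha_{\ell-1}$, then*
$$\|u\|_\lambda^2\asymp\lambda^{-\alpha}(\log\lambda)^\ell .$$
*Moreover, $u\in V^\alpha M_f$ if and only if $\int_1^\infty\|u\|_\lambda^2\,\lambda^{\beta-1}d\lambda<\infty$ for all $\beta<\alpha$.*

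For $M=\mathcal O_X$, $k=0$ and $a=(1,\dots,1)$ we have $\|g\otimes1\|_\lambda^2=\int_B|g|^2e^{-\lambda|f|^2}\delta^\nu$. The last assertion is then the theorem of [2] for $r=1$, and its extension to ideals [1] for any $r$. The intersection complex of a singular variety gives in the same way the version for multiplier modules [9]. The filtrations for varying $a$ determine the multivariate filtration, whose lowest Hodge piece was identified with mixed multiplier ideals by D. Davis and R. Yang [7]. All these comparison theorems concern $F_0$ only. Theorem (0.1) covers every $F_kV^\alpha$, and hence the Hodge ideals and the higher multiplier ideals, which are read off from these pieces, see [6], [17], [26].

The closest earlier result beyond $F_0$ is due to D. Davis, A.C. Lőrincz and R. Yang [4], see also [15]. For $M=\mathcal O_X$ and $r=1$ they describe $V$ on the localization of $M_f$ by the poles of the zeta functions which pair $u$ with all other sections and all test functions. The pole orders give the order of nilpotence of $N$ on the class of $u$. They also show that pairing $u$ with itself is not sufficient. In (0.1) a single positive function of $\lambda$ determines both the order and the weight of $u$, with no restriction on $M$, $r$, $k$ or $\alpha$.

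The norm is provided by the following local Hodge–Riemann relation.

**0.3. Theorem.** *For $\nu>2k$ the form $Q_\lambda$ on $A_k$ has a Hodge norm.*

The case $k=0$ is essentially the positivity theorem of [4], a special case of which is in [5]. The rule of alternating signs is the one proposed by W. Schmid and K. Vilonen [25] for global sections on flag varieties.

For example, let $M=\mathcal O_X$, $r=a_1=1$ and $u=g_0\otimes1+g_1\otimes\partial_t$. Then
$$\|u\|_\lambda^2=|g_0+\lambda\Pi(\bar fg_1)|^2+\lambda|g_1|^2-\lambda^2|(1-\Pi)(\bar fg_1)|^2,$$
where $|\cdot|$ is the norm of $L^2(B,\delta^\nu e^{-\lambda|f|^2})$ and $\Pi$ is the orthogonal projection to the closure of $A_0$.

Corollary (0.2) has the shape of Schmid's norm estimate [24]. We obtain the powers of the logarithm by first bounding flat sections and then comparing with a model, as C. Sabbah and C. Schnell [20] do for variations on a punctured disk. Here the spaces have infinite dimension, the Hodge filtration has infinite length, and sections are only approximately flat. The curvature estimate for the period map is replaced by the differential inequality in (4.2). The lower bound uses Sabbah's duality theorem [19], as in [4].

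In Sect. 1 we construct an auxiliary variation of Hodge structure from $\mathcal D_Y$. In Sect. 2 we collect the facts needed about Hodge modules. In Sect. 3 we prove Theorem (0.3) by means of harmonic forms. In Sect. 4 we study one-parameter families of Hodge norms, and in Sect. 5 we prove Theorem (0.1).

## 1. Hodge Norms

**1.1.** The definition of a Hodge norm applies to any Hermitian form $Q$ on a filtered space $0=A_{-1}\subset A_0\subset\dots\subset A_k$. Let $\hat A_j$ be the completions. On $A_0$ the squared norm is $Q$. For $u\in A_j$, the projection $Pu\in\hat A_{j-1}$ is determined by $Q(Pu,v)=Q(u,v)$ for all $v\in A_{j-1}$, and
$$\|u\|^2=\|Pu\|^2+(-1)^j\bigl(Q(u,u)-Q(Pu,Pu)\bigr).\tag{1.1.1}$$
So a Hodge norm is unique, and it restricts to the Hodge norm of each $A_j$.

**1.2.** By a *variation* on a complex manifold we mean an $\mathcal O$-module $\mathcal E$ with the following data:

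- a flat connection $\nabla$;
- an exhaustive filtration by subbundles $F_j$ of finite rank, with $F_{-1}=0$ and $\nabla F_j\subset\Omega^1\otimes F_{j+1}$;
- a flat Hermitian form which has a Hodge norm on every fiber of every $F_j$.

This is a polarized complex variation of Hodge structure, possibly of infinite rank. We write $\mathcal E_j\simeq\mathrm{Gr}^F_j\mathcal E$ for its smooth Hodge bundles. Pull-backs and tensor products of variations are variations.

For a smooth function $\phi$ and $P,P'\in\mathcal D_Y$, put $S_\phi(P,P')=P\overline{P'}\phi$. This is a flat sesquilinear form on the left $\mathcal D_Y$-module $\mathcal D_Y$, which we filter by the order. Put $\omega_B=-i\partial\bar\partial\log\delta$ and $t'_i=\lambda^{a_i/2}t_i$.

**1.3. Lemma.** *There are variations $\mathcal H$ on $B$ and $\mathcal G$ on $\mathbb C^r$, and a filtered morphism of connections $\mathcal D_Y\to\mathcal H\boxtimes\mathcal G$. This morphism is bijective on $F_k$ for $k\le\nu$, and pulls back the polarization to $S_w$.*

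*Let $k\le\nu$. If $P\in F_k\mathcal D_X=F_k\mathcal H$ has homogeneous parts $P_j\in\mathrm{Sym}^jT_X$ in the coordinates $x$, then*
$$|P|^2\asymp\delta^\nu\textstyle\sum_j|P_j|^2_{\omega_B},\tag{1.3.1}$$
*with constants depending only on $n,\nu$. If $P=\sum_{|b|\le k}c_b\partial_{t'}^b\in F_k\mathcal G$, then*
$$C^{-1}(1+|t'|)^{-2k}\le\frac{|P|^2}{e^{-|t'|^2}\sum_b|c_b|^2}\le C(1+|t'|)^{2k},\tag{1.3.2}$$
*with $C$ independent of $\lambda$.*

*Proof.* Assume $x_0=0$. Give the trivial flat bundle $\mathbb C^{1+n}$ the form $|v_0|^2-\sum_{i>0}|v_i|^2$. The section $\mathbf e=(R,x)$ has square $\delta$. Taking $F_0=\mathcal O\mathbf e$ and $F_1$ the whole bundle, we get the standard variation on the ball. Its Hodge norm is
$$|c\,\mathbf e+(0,\xi)|^2=\delta^{-1}|c\delta-\xi\cdot\bar x|^2+\delta|\xi|^2_{\omega_B},\qquad|\xi|^2_{\omega_B}=\delta^{-1}|\xi|^2+\delta^{-2}|\xi\cdot\bar x|^2.$$
This is comparable to $\delta(|c|^2+|\xi|^2_{\omega_B})$ with absolute constants.

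Let $\mathcal H$ be the $\nu$-th symmetric power, and send $P$ to $P\mathbf e^\nu$. The polarization pulls back to $P\overline{P'}\delta^\nu$, and
$$P\mathbf e^\nu=\textstyle\sum_j\nu(\nu-1)\cdots(\nu-j+1)\,\mathbf e^{\nu-j}P_j .$$
This gives the bijectivity and (1.3.1).

Let $\mathcal G=\mathcal D_{\mathbb C^r}$ with the form defined by $e^{-|t'|^2}$. Fix a point $t'$. Since
$$e^{\bar t'\cdot\tau+t'\cdot\bar\tau}e^{-|t'+\tau|^2}=e^{-|t'|^2}e^{-|\tau|^2},$$
the elements $(\partial_{t'}+\bar t')^b$ of the fiber are orthogonal, with squares $(-1)^{|b|}b!\,e^{-|t'|^2}$. So $\mathcal G$ is a variation, and (1.3.2) follows by a change of basis. ∎

## 2. $V$-Filtration and Polarization

**2.1.** Let $V^j\mathcal D_Y$ be generated over $\mathcal O_Y$ by the operators $t^b\partial_t^{b'}P$ with $P\in\mathcal D_X$ and $a\cdot(b-b')\ge j$. The filtration $V$ on $M_f$ is the unique good filtration over $V^\bullet\mathcal D_Y$, indexed discretely and left continuously by $\mathbb Q$, such that $s-\alpha$ is locally nilpotent on $\mathrm{Gr}_V^\alpha$, see [13], [16], [18].

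We view $M_f$ as a sheaf on $X$, and write $\Gamma$ for sections near $\bar B$. The $V^\alpha_\ell$ are unions of coherent $\mathcal O_X$-modules, $s$ is $\mathcal O_X$-linear, and $\mathcal O_Y$ acts on each section through $\mathcal O_X[t]$. Cartan's theorems A and B give the following two facts.

(a) There are $u_1,\dots,u_q\in\Gamma(M_f)$ and $c_0>0$ such that, for any $\gamma$, each element of $\Gamma(V^\gamma M_f)$ is a finite sum of terms $Pt^b\partial_t^{b'}u_i$ with $P\in\Gamma(\mathcal D_X)$ and $a\cdot(b-b')\ge\gamma-c_0$.

(b) For $\alpha<\gamma$, the space $\Gamma(V^\alpha M_f)/\Gamma(V^\gamma M_f)$ is a finite direct sum of generalized eigenspaces of $s$. The one for the eigenvalue $\beta$ comes from $\Gamma(V^\beta M_f)$ and is identified with $\Gamma(\mathrm{Gr}_V^\beta M_f)$. In this space
$$\Gamma(W_\ell)=\textstyle\sum_{0\le j\le p,\ p-2j\le\ell}N^j\,\mathrm{Ker}\,N^{p+1}.$$

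**2.2. Deformation to the normal cone.** Define $\varpi:Y\times\mathbb C\to Y$ by $\varpi(x,t,z)=(x,z^at)$, where $z^at=(z^{a_i}t_i)_i$. Put $\widetilde M=(\varpi^*M_f)[z^{-1}]$, and write $\tilde u=\varpi^*u$. Then
$$\partial_zz\,(z^j\tilde u)=z^j\,\varpi^*\bigl((s-|a|+j+1)u\bigr).$$
For $u\in V^\alpha M_f$ and $\beta\in\alpha+\mathbb Z$, consider the section
$$z^{\beta-\alpha+|a|-1}\,\tilde u.\tag{2.2.1}$$
For fixed $\beta$ these sections generate $V^\beta\widetilde M$, where $V$ is taken along $z=0$. Indeed, the filtration which they generate has the defining properties. Since $\mathcal O_{Y\times\mathbb C}$ is flat over the Rees algebra of $V^\bullet\mathcal O_Y$, we get the usual formula
$$\mathrm{Gr}_V^\beta\widetilde M=\mathcal O_Y\otimes_{\mathrm{Gr}_V\mathcal O_Y}\textstyle\bigoplus_{\alpha\in\beta+\mathbb Z}\mathrm{Gr}_V^\alpha M_f,\tag{2.2.2}$$
compatibly with $N$, see [1] and [22], 2.30. The tensor product is exact, and it kills no nonzero homogeneous germ at a point where $t_i=0$ for all $i$ with $a_i>0$. So it preserves the exact weight of such a germ.

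**2.3. Hermitian duality.** A pairing on a regular holonomic module $L$ is a $\mathcal D\otimes\bar{\mathcal D}$-linear map from $L\otimes\bar L$ to the sheaf $\mathcal Db$ of distributions. It is *perfect* if it identifies $L$ with $C(L)=\mathcal Hom_{\bar{\mathcal D}}(\bar L,\mathcal Db)$. By [14], $C$ is an exact anti-equivalence on regular holonomic modules. So a perfect pairing outside a hypersurface extends uniquely to a perfect pairing on the minimal extension.

The Hermitian polarization of the generic variation of $M$ thus defines the perfect pairing $S$ on $M_f$. Its pull-back on $\{z\ne0\}$ defines a perfect pairing $\widetilde S$ on the minimal extension inside $\widetilde M$. This submodule contains $V^\beta\widetilde M$ for $\beta>0$.

Let $\beta\in(0,1]$, and let $\chi(|z|)$ be a cut-off function equal to $1$ near $0$. For $\xi,\xi'\in V^\beta\widetilde M$ and a test function $\phi$ on $Y$, consider
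$$\mathrm{Res}_{\tau=-\beta}\,\bigl\langle\widetilde S(\xi,\xi'),\,|z|^{2\tau}\chi\phi\bigr\rangle .\tag{2.3.1}$$
Sabbah's theorem [19] states that this defines a perfect pairing on $\mathrm{Gr}_V^\beta\widetilde M$, which induces perfect pairings between $\mathrm{Gr}^W_\ell$ and $\mathrm{Gr}^W_{-\ell}$. See also [4], Sect. 4.

**2.4. Logarithmic complex.** Let $Z$ be the support of $M$, of dimension $d$. We shrink $X$ around $\bar B$ whenever necessary. Choose a holomorphic function $h$ with $|h|<1/3$ such that $U=Z\setminus\{h=0\}$ is smooth and dense in $Z$, and such that $M$ is, outside $\{h=0\}$, the direct image of a variation $(\mathcal V,S_{\mathcal V})$ on $U$. Let $\pi:Z'\to Z$ be a resolution by blow-ups over $\{h=0\}$ such that $E=Z'\setminus U$ is a divisor with simple normal crossings. Put $\iota=(\pi,f\pi):Z'\to Y$. For $M=\mathcal O_X$ one can take $h$ constant and $Z'=U=X$.

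In a chart where $E=\{z_1\cdots z_m=0\}$, put
$$\omega_{\log}=\textstyle\sum_{j\le m}i\,dz_j\wedge d\bar z_j/|z_j|^2+\sum_{j>m}i\,dz_j\wedge d\bar z_j .$$
Call two metrics *log-equivalent* if, locally on $Z'$, each is at most $C|\log|h||^C$ times the other.

Let $\mathcal V^{>0}$ be the Deligne extension whose residues have eigenvalues in $(0,1]$. The following facts are in [24], [3]. Sections of $\mathcal V^{>0}$ have norm $O(|h|^\varepsilon)$ for some $\varepsilon>0$. The Higgs field is bounded for $\omega_{\log}$. Each $\mathrm{Gr}^F_j\mathcal V^{>0}$ is locally free, and has a local frame in which the Hodge metric is log-equivalent to a diagonal metric with entries $|z_1|^{2b_1}\cdots|z_m|^{2b_m}$, where $b\in(0,1]^m$.

Consider the filtered de Rham complex of right $\iota^{-1}\mathcal D_Y$-modules
$$K^p=\Omega^p_{Z'}(\log E)\otimes\mathcal V^{>0}\otimes\iota^*\mathcal D_Y,\qquad F_kK^p=\Omega^p_{Z'}(\log E)\otimes F_{k+p-d}(\mathcal V^{>0}\otimes\iota^*\mathcal D_Y).$$
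We pass from right to left modules by the transposition $P\mapsto P^t$. By [22], 3.11, the complex $R\iota_*K[d]$ is the filtered direct image of the mixed Hodge module obtained by extending $\mathcal V$ by zero to $Z'$. It is strict by [22], 2.14. In particular,
$$R^d\iota_*F_kK\to R^d\iota_*\mathrm{Gr}^F_kK\quad\text{is surjective.}\tag{2.4.1}$$
The module $M_!=R^d\iota_*K$ is the extension by zero of $M_f|_{h\ne0}$, so it has no nonzero quotient supported in $\{h=0\}$. The surjection $M_!\to M_f$ underlies a morphism of mixed Hodge modules, so it is surjective on each $F_k$.

Let $(\mathcal A,F)$ be the Dolbeault resolution of $(K,F)$. A *representative of level $\le k$* of $u\in\Gamma(F_kM_f)$ is a closed section $\eta$ of $F_k\mathcal A^d$ near $\pi^{-1}(\bar B)$ whose class maps to $u$. Representatives exist by Cartan's theorem B. If $\eta$ represents $u$, then $\eta P^t$ represents $Pu$.

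For $d$-forms on $U$ with values in $\mathcal V\otimes\iota^*\mathcal D_Y$, put
$$Q^\phi(\eta,\eta')=(i/2)^d(-1)^{d(d-1)/2}\int_U(S_{\mathcal V}\otimes S_\phi)(\eta\wedge\overline{\eta'}).$$

**2.5. Lemma.** *If $\eta,\eta'$ represent $u,v$, then $\langle S(u,v),\phi\rangle=Q^\phi(\eta,\eta')$.*

*Proof.* Sections of $\mathcal A$ are $O(|h|^\varepsilon)$ for $\omega_{\log}$. So the integral converges, and Stokes' formula has no boundary term along $E$. Since $S_\phi$ is flat, the integral depends only on the classes of $\eta,\eta'$, and it defines a pairing on $M_!$.

Outside $\{h=0\}$ the classes are represented by holomorphic $d$-forms, and the formula is the definition of the direct image of $S_{\mathcal V}$. The difference of the two pairings is therefore a morphism $M_!\to C(M_!)$ whose image is supported in $\{h=0\}$. Hence it is zero. ∎

In particular, $S(u,v)$ has order at most $2k$ for $u,v\in F_kM_f$. For $\nu>2k$ the function $\delta^\nu$ is a $C^{2k}$-limit of test functions on $B$. So $Q_\lambda$ is well defined on $A_k$, and (2.5) holds for $\phi=w$ and representatives of level $\le k$.

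## 3. Harmonic Forms

**3.1.** We use a metric of the type introduced by L. Saper [23]. There is an effective divisor $G$ with support $E$ such that $-G$ is $\pi$-ample. Let $1_G$ and $1_{E_j}$ $(j\ge1)$ be the canonical sections for $G$ and for the components of $E$. For suitable smooth metrics and constants, the functions
$$\psi_0=\log|1_G|^2+C|x|^2-C',\qquad\psi_j=\psi_0+\varepsilon\log|1_{E_j}|^2$$
are at most $-1$, and each $i\partial\bar\partial\psi_j$ extends from $U$ to a Kähler form on $Z'$. Put $\Psi=-\sum_{j\ge0}\log(-\psi_j)$. Then
$$\omega_0:=i\partial\bar\partial\Psi=\sum_{j\ge0}\Bigl(\frac{i\partial\bar\partial\psi_j}{-\psi_j}+\frac{i\partial\psi_j\wedge\bar\partial\psi_j}{\psi_j^2}\Bigr).$$
So $\partial\Psi$ is bounded for $\omega_0$. Moreover $\omega_0$ is log-equivalent to $\omega_{\log}$, because $-\psi_j\asymp|\log|h||$ and $\partial(\psi_j-\psi_0)$ equals $\varepsilon\,dz_j/z_j$ up to a smooth form.

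We give $U_B=U\cap B$ the Kähler metric $\omega=\omega_0+\omega_B$. It is complete, since the exhaustion $-\Psi-\log\delta$ has bounded gradient. We also have $\omega=\bar\partial\mu$ with $\mu=-i\partial(\Psi-\log\delta)$, and $|\mu|$ is bounded independently of $B$.

**3.2.** Let $\mathcal E$ be a variation on $U_B$. A $(p,q)$-form with values in $\mathcal E_j$ is said to have *level* $j+d-p$. The forms of a given level are the sections of a bundle of finite rank. We have $\nabla=D'+D''$, where $D''=\bar\partial+\theta$ preserves the level, $\theta$ is the Higgs field, and $D'$ lowers the level by one. The operator $D''$ depends only on $\mathrm{Gr}^F(\mathcal E,\nabla)$.

Deligne's Kähler identities ([27], Sect. 2) are local, and involve only finitely many levels at a time. So they hold here. They give $[\Lambda,D'']=-iD'^*$ and, for $\eta$ with compact support,
$$\|\nabla\eta\|^2+\|\nabla^*\eta\|^2=2(\|D'\eta\|^2+\|D'^*\eta\|^2)=2(\|D''\eta\|^2+\|D''^*\eta\|^2).\tag{3.2.1}$$

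We next apply the argument of [10], [12], see also [11]. Since $\omega=D''\mu+\mu D''$ as operators, we have
$$\deg-d=[\omega,\Lambda]=D''[\mu,\Lambda]+[\mu,\Lambda]D''+iD'^*\mu+i\mu D'^* .$$
Apply this to $\eta$ and take the inner product with $\eta$. By (3.2.1) we get
$$\|\eta\|^2\le C(\|D''\eta\|^2+\|D''^*\eta\|^2)\quad\text{if }\deg\eta\ne d,\tag{3.2.2}$$
where $C$ is independent of $B$ and $\mathcal E$. By completeness, the forms with compact support are dense for the graph norm of $(D'',D''^*)$, see [8], VIII.3. So (3.2.1) and (3.2.2) extend to its domain.

Let $\mathbb H_j$ be the space of $L^2$ forms of degree $d$ and level $j$ killed by $D''$ and $D''^*$. We obtain three consequences.

(a) A $D''$-closed $L^2$ form $\xi$ of degree $d+1$ and level $j$ equals $D''\gamma$, where $\gamma$ has level $j$ and $\|\gamma\|^2\le C\|\xi\|^2$.

(b) The elements of $\mathbb H_j$ are killed by $\nabla$ and $\nabla^*$. They are primitive, because $\Lambda$ sends them to harmonic $L^2$ forms of degree $d-2$.

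(c) Let $\eta$ be a $\nabla$-closed $L^2$ form of degree $d$ and level $\le k$, and let $[\eta]$ be its orthogonal projection to $\mathbb H_{\le k}=\bigoplus_{j\le k}\mathbb H_j$. Then $\eta-[\eta]$ is an $L^2$-limit of forms $\nabla\gamma$, with $\gamma$ smooth, compactly supported and of level $\le k$.

To see (c), note that the component $\eta_k$ of level $k$ is $D''$-closed. By (3.2.2) in degree $d-1$, we have $\eta_k-[\eta_k]=D''\gamma$ with $\gamma\in L^2$ and $D''^*\gamma=0$. Approximate $\gamma$ in the graph norm. By (3.2.1), $\nabla\gamma$ is a limit of the required type. The form $\eta-[\eta_k]-\nabla\gamma$ is closed of level $\le k-1$, and we conclude by induction.

From now on $\mathcal E=\mathcal V\otimes\iota^*(\mathcal H\boxtimes\mathcal G)$ and $\nu>2k$. By (1.3), forms of level $\le k$ can be viewed as forms with values in $\mathcal V\otimes\iota^*\mathcal D_Y$. So only their norms depend on $B,\nu,\lambda$.

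**3.3. Lemma.** *Let $B'\Subset B$ be balls, $\nu,\nu'>2k$, and $\eta$ a form of level $\le k$. On $U_{B'}$, the density $|\eta|^2dV$ for $(B',\nu',\lambda)$ is at most $C$ times the density for $(B,\nu,\lambda)$, where $C$ is independent of $\eta$ and $\lambda$. If the balls are concentric and $\nu'=\nu$, then $C$ depends only on $n,\nu$.*

*Proof.* In the concentric case with $\nu'=\nu$, put $\kappa=\delta/\delta'\ge1$. Then $\omega_B\le\omega_{B'}\le\kappa^2\omega_B$, and the same holds after adding $\omega_0$. Diagonalizing the two metrics, we see that the density of a scalar $(p,q)$-form is multiplied by at most $\kappa^{2(d-p)}$.

The $(p,q)$-part of $\eta$ has values in $\mathcal V\otimes F_j\mathcal H\otimes\mathcal G$ with $j=k+p-d$. By (1.3.1), the squared norm on this bundle is multiplied by at most $C\kappa^{2j-\nu}$. The total factor is at most $C\kappa^{2k-\nu}\le C$.

In general $\delta$ is bounded below on $B'$, and the same computation gives the factor $C\delta'^{\,\nu'-2k}$. ∎

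In particular, representatives of level $\le k$ are $L^2$ on $U_B$. The lemma also holds for the quotient norms on $\mathrm{Gr}^F\mathcal E$.

**3.4. Proposition.** *The projections $[\eta]$ of the representatives of level $\le k$ are dense in $\mathbb H_{\le k}$.*

*Proof.* By induction on $k$, it is enough to approximate each $\xi\in\mathbb H_k$ by the components $[\eta_k]$.

We first approximate $\xi$ by $D''$-closed forms which extend across the sphere and decay along $E$. Let $B^+$ be a larger concentric ball and $\varepsilon>0$. Let $\|\cdot\|_+$ be the $L^2$ norm for $B^+$ with the additional weight $|h|^{-2\varepsilon}$. This is the norm of the variation for $B^+$, tensored with the flat unitary line bundle $\mathcal Oh^{-\varepsilon}$. The operator $D''$ on forms of level $k$ is unchanged.

Take cut-off functions $\chi_m\to1$ with compact support in $U_B$ and $\sup|d\chi_m|\to0$. The form $D''(\chi_m\xi)=\bar\partial\chi_m\wedge\xi$ has compact support. So we can choose $B^+$ and $\varepsilon$, depending on $m$, such that its norm $\|\cdot\|_+$ tends to $0$. By (3.2)(a) it equals $D''\gamma_m$ on $U_{B^+}$, with $\|\gamma_m\|_+\to0$. Put $\zeta_m=\chi_m\xi-\gamma_m$. Then $D''\zeta_m=0$ and $\|\zeta_m\|_+<\infty$. By the uniform bound in (3.3), $\zeta_m\to\xi$ in $L^2$ on $U_B$.

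We now compare $\zeta_m$ with representatives. Let $\mathcal L$ be the sheaf on $Z'$ of forms $\zeta$ of level $k$ with values in $\mathrm{Gr}^F(\mathcal V\otimes\iota^*\mathcal D_Y)$ such that, locally, $|h|^{-\varepsilon}\zeta$ and $|h|^{-\varepsilon}\bar\partial\zeta$ are $L^2$ for some $\varepsilon>0$. This condition is unchanged if the metrics are replaced by log-equivalent ones. So $(\mathcal L,D'')$ is a complex of fine sheaves containing $\mathrm{Gr}^F_k\mathcal A$. We claim that the inclusion is a quasi-isomorphism.

It is enough to prove this for $\bar\partial$ and fixed $p$. By (2.4), we are reduced to scalar $(0,q)$-forms on a punctured polydisk, with the metric $\omega_{\log}$ and a weight $|z|^{2b}$ with all $b_j\in(0,1]$. Let $z_E$ be the product of the coordinates defining $E$. A holomorphic function satisfies the integrability condition if and only if it extends across $E$. For $q>0$ we use the weight
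$$|z|^{2b}|z_E|^{-\varepsilon}\exp\bigl(-\textstyle\sum_{z_j\mid z_E}|z_j|^\varepsilon-\sum_{z_j\nmid z_E}|z_j|^2\bigr).$$
Its curvature is at least $c|z_E|^\varepsilon\omega_{\log}$, and the canonical bundle is isometrically trivial. Hörmander's theorem ([8], VIII.6.1) then solves $\bar\partial$ with the loss of a factor $|z_E|^{-\varepsilon}$ in the weight. Since $\varepsilon$ can be taken arbitrarily small, the claim follows.

By the claim, (2.4.1) and Cartan's theorem B, we have $\zeta_m=\eta_k+D''\gamma$ near $\pi^{-1}(\bar B)$. Here $\eta$ is a representative of level $\le k$, and $\gamma$ is a section of $\mathcal L$. By (3.3), $\gamma$ is $L^2$ on $U_B$, so $D''\gamma$ is orthogonal to $\mathbb H_k$. Thus $[\eta_k]=[\zeta_m]$, and this tends to $\xi$. ∎

**3.5. Proof of Theorem (0.3).** For a primitive $(d-q,q)$-form with values in $\mathcal E_j$, the integrand of $Q^w$ is $(-1)^{j+q}$ times the $L^2$ density, after a constant normalization of the latter. The exponent $j+q$ is the level. Let $\eta,\eta'$ be representatives of level $\le k$ of $u,v\in A_k$. By (2.5), (3.2)(b), (3.2)(c) and Stokes' formula,
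$$Q_\lambda(u,v)=Q^w(\eta,\eta')=Q^w([\eta],[\eta'])=\textstyle\sum_j(-1)^j([\eta_j],[\eta'_j]).$$
Together with (3.4), this shows that $[\eta]$ depends only on $u\in A_k$. It also follows from (3.4) that the image of $A_j$ is dense in $\mathbb H_{\le j}$ for each $j\le k$.

It remains to show that $[\eta]=0$ implies $u=0$. Let $\phi$ be a test function on $B\times\mathbb C^r$, and let $\eta'$ represent a section $v$ of any level. The functional $Q^\phi(\cdot,\eta')$ is $L^2$-continuous on forms of level $\le k$, and it kills $\nabla\gamma$ if $\gamma$ has compact support. So $\langle S(u,v),\phi\rangle=0$ by (3.2)(c). The sections $v$ generate $M_f$ on $B$, and $S$ is perfect. Hence $u=0$ on $B$.

Thus $\|u\|_\lambda=\|[\eta]\|$ is a Hodge norm. ∎

**3.6. Corollary.** *For $u\in A_k$,*
$$\|u\|_\lambda=\inf\{\|\eta\|_{L^2(U_B)}:\eta\text{ is a representative of }u\text{ of level}\le k\}.\tag{3.6.1}$$
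*If $B'\Subset B$ and $\nu,\nu'>2k$, there is a constant $C$ independent of $\lambda$ with*
$$\|u\|_{B',\nu',\lambda}\le C\|u\|_{B,\nu,\lambda}.\tag{3.6.2}$$
*For a test function $\phi$ on $B\times\mathbb C^r$, there is a constant $C$ such that, for $u,v\in A_k$, $0<|z|\le1$ and $\lambda=|z|^{-2}$,*
$$|\langle S(u,v),\phi(x,z^{-a}t)\rangle|\le C\|u\|_\lambda\|v\|_\lambda .\tag{3.6.3}$$

*Proof.* The first formula follows from (3.2)(c), and the second then follows from (3.3). In the coordinates $(x,t')$, the functions $\phi(x,z^{-a}t)$ are rotations of $\phi$. By (1.3), their pairings are uniformly bounded on $F_k$ with respect to the Hodge norm. So the third formula follows from (2.5) and (3.6.1). ∎

## 4. Families of Hodge Norms

**4.1.** A *flow* consists of the following data:

- a Hilbert space $\hat A_m$ with closed subspaces $\hat A_0\subset\dots\subset\hat A_m$;
- a bounded operator $T:\hat A_{m-1}\to\hat A_m$ with $T\hat A_j\subset\hat A_{j+1}$;
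- a smooth family $Q_y$ $(y\ge1)$ of bounded Hermitian forms, each having a Hodge norm which defines the topology.

We require
$$-\partial_yQ_y(u,v)=Q_y(Tu,v)=Q_y(u,Tv)\qquad(u,v\in\hat A_{m-1}).\tag{4.1.1}$$
In this section, norms and inner products are the Hodge ones at $y$, and a prime denotes $\partial_y$.

Let $\Pi_j$ be the projection to the $j$-th Hodge component, and write $v_j=\Pi_jv$. The $\Pi_j$ are smooth in $y$, since $Q_y$ is invertible on each $\hat A_j$. By the symmetry in (4.1.1), we have $T=T_++T_0+T_-$, where the terms have degree $1,0,-1$. Moreover $T_0$ is symmetric, and $(T_+u,v)=-(u,T_-v)$ on $\hat A_{m-1}$.

Let $v\in\hat A_{m-1}$ be constant. Differentiating the relation $Q_y(\sum_{i>j}v_i,\hat A_j)=0$ gives $(\sum_{i\le j}v_i)'=-T_-v_{j+1}$. Hence $\Pi_j'=[T_-,\Pi_j]$ on $\hat A_{m-1}$.

Put $\Sigma=\sum_j(-1)^j\Pi_j$. Then $(u,v)=Q_y(\Sigma u,v)$ and $\Sigma'=-2\Sigma T_-$. For constant $u,v\in\hat A_{m-1}$ this gives
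$$(u,v)'=((2T_+-T)u,v)=(u,(2T_+-T)v).\tag{4.1.2}$$
Finally, differentiate $T_+=\sum_j\Pi_{j+1}T\Pi_j$. Since $[T_-,T]$ has no component of degree $1$, we get
$$T_+'=[T_-,T_+]\quad\text{on }\hat A_{m-2}.\tag{4.1.3}$$

**4.2. Proposition.** *Let $v\in\hat A_k$ with $k\le m-2$, and assume $\|Tv\|=O(e^{-\varepsilon y})$ for some $\varepsilon>0$. Put $J=\|T_+v\|^2+\|T_-v\|^2$. Then $\|v\|$ has a finite limit as $y\to\infty$, and $\int_1^\infty yJ\,dy<\infty$.*

*Proof.* By (4.1.2) and (4.1.3),
$$(\|v\|^2)'=2\,\mathrm{Re}(T_+v,v)-\mathrm{Re}(Tv,v),$$
$$(T_+v,v)'=J-(T_+v,Tv),\qquad(Tv,v)'=2(Tv,T_+v)-\|Tv\|^2 .$$
Therefore
$$(\|v\|^2)''=2J-4\,\mathrm{Re}(T_+v,Tv)+\|Tv\|^2 .\tag{4.2.1}$$

Since $v$ has only $k+1$ components, the Cauchy–Schwarz bound for $(T_+v,v)$ can be improved. We have $\sum_j\|v_j\|\|v_{j+1}\|\le\kappa\|v\|^2$ with $\kappa=\cos(\pi/(k+2))<1$. We also have
$$|(T_+v_j,v_{j+1})|^2\le\|T_+v_j\|\,\|T_-v_{j+1}\|\,\|v_j\|\,\|v_{j+1}\|.$$
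Taking square roots, summing over $j$ and applying the Cauchy–Schwarz inequality, we get
$$4|(T_+v,v)|^2\le2\kappa J\|v\|^2.\tag{4.2.2}$$

Put $\Phi=\|v\|^2+1+e^{-\varepsilon y}$, and fix $\kappa<\kappa_1<1$. For large $y$, (4.2.1) and (4.2.2) give
$$\Phi''\ge2\sqrt{\kappa_1}\,J+\tfrac12\varepsilon^2e^{-\varepsilon y},\qquad(\Phi')^2\le(2\kappa_1J+Ce^{-2\varepsilon y})\,\Phi .$$
Hence $\Phi\Phi''\ge(1+c)(\Phi')^2$ for large $y$, where $c=\kappa_1^{-1/2}-1>0$. This says that $\Phi^{-c}$ is concave.

A positive concave function on a half-line $[y_0,\infty)$ is nondecreasing. So $\Phi$ is nonincreasing there, and converges. Integration by parts gives $\int_{y_0}^\infty(y-y_0)\Phi''dy\le\Phi(y_0)$, which proves the last assertion. ∎

**4.3. Proposition.** *Let $u\in\hat A_k$ with $k+p\le m-2$, and assume $\|T^{p+1}u\|=O(e^{-\varepsilon y})$. Then*
$$\|T^ju\|^2=O(y^{p-2j})\qquad(0\le j\le p).$$
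*If $(u_1,p_1)$ and $(u_2,p_2)$ are two such pairs, then $y^{i+j-(p_1+p_2)/2}(T^iu_1,T^ju_2)$ converges for $0\le i\le p_1$ and $0\le j\le p_2$.*

*Proof.* Let $R_p=\mathbb C[\sigma]/(\sigma^{p+1})$, filtered by the degree, with the operator $\sigma$ and the forms
$$q_y(\sigma^i,\sigma^j)=(-\partial_y)^{i+j}y^p .$$
This is a flow. For $p=1$ it is clear, and $R_p$ is the $p$-th symmetric power of $R_1$. The map $g_y:\sigma^j\mapsto y^{j-p/2}\sigma^j$ is a filtered isometry from $q_1$ to $q_y$. Hence
$$\|\sigma^j\|^2=c_j\,y^{p-2j},\qquad g_y^{-1}\sigma_\pm(y)g_y=y^{-1}\sigma_\pm(1).\tag{4.3.1}$$

The tensor product of our flow with the dual of $R_p$ is again a flow. Its $j$-th filtration step $(j\le m)$ consists of the maps $\varphi:R_p\to\hat A_m$ with $\varphi(\sigma^i)\in\hat A_{i+j-p}$ for $0\le i\le p$. Its operator is $\varphi\mapsto T\varphi-\varphi\sigma$, and its Hodge norm is the Hilbert–Schmidt norm.

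The map $\varphi(\sigma^j)=T^ju$ $(0\le j\le p)$ lies in the step $k+p$. It satisfies the hypothesis of (4.2), because $T\varphi-\varphi\sigma$ kills $\sigma^j$ for $j<p$ and sends $\sigma^p$ to $T^{p+1}u$. So $\|\varphi\|$ is bounded, and the first assertion follows from (4.3.1). We also get $\int yJ\,dy<\infty$ for $J=\sum_\pm\|T_\pm\varphi-\varphi\sigma_\pm\|^2$.

For two pairs, let $J=J_1+J_2$, and put
$$\psi(y)=g_y^{-1}\varphi_2^*\varphi_1g_y:(R_{p_1},q_1)\to(R_{p_2},q_1),$$
where the adjoint is taken for the Hodge norms. The numbers in the statement are the matrix coefficients of $\psi$. The relation $T_+^*=-T_-$ and (4.3.1) give
$$\|\sigma_\pm(1)\psi-\psi\sigma_\pm(1)\|\le Cy\sqrt J .$$
Each $R_p$ is irreducible under $\sigma_\pm$, since its Hodge components are lines linked by $\sigma_+$. By Schur's lemma, the maps commuting with $\sigma_\pm$ are the scalars if $p_1=p_2$, and zero otherwise. The distance from $\psi$ to this space is therefore $O(y\sqrt J)$, and belongs to $L^2(dy/y)$.

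By (4.1.2) and (4.3.1), we have $\|y\psi'\|\le C(1+y\sqrt J)$. So $\psi$ is uniformly continuous in $\log y$, and the distance tends to $0$. If $p_1=p_2$, then $\mathrm{tr}\,\psi=(\varphi_1,\varphi_2)$ converges, by (4.2) applied to the linear combinations of $\varphi_1$ and $\varphi_2$. So $\psi$ converges in both cases. ∎

## 5. Growth of Sections

**5.1.** Let $\nu>2m$ and $y=\log\lambda$. The coordinate $t$ is bounded on $\iota(U_B)$. So (1.3.2) and (3.6.1) show that the norms $\|\cdot\|_\lambda$ on $A_m$ are pairwise equivalent, and that $s:A_j\to A_{j+1}$ is bounded for $j<m$.

In the same way, the form defined by $\delta^\nu\chi(t)$ is bounded by a constant times the $C^{2m}$-norm of $\chi$ on a fixed compact set. So $Q_\lambda$ is smooth in $y$. We have $s^tw=-\partial_yw$, and this function is real. It follows that, for every real $\beta$, the completions $\hat A_j$ form a flow with
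$$Q_y=\lambda^\beta Q_\lambda,\qquad T=s-\beta.\tag{5.1.1}$$

**5.2. Lemma.** *There is a constant $c>0$ with the following property. For any $\gamma$ and any $u\in\Gamma(V^\gamma M_f)$, we have $\|u\|_\lambda^2=O(\lambda^{c-\gamma})$ for all sufficiently large $\nu$.*

*Proof.* Choose representatives $\eta_i$ of the sections $u_i$ in (2.1)(a), all of level $\le k_0$. Put $c=c_0+k_0|a|$. Then $u$ is represented by a finite sum of forms $\eta_i\cdot(Pt^b\partial_t^{b'})^t$. After reordering, this is a finite sum of fixed forms with values in $\mathcal V^{>0}\otimes\pi^*\mathcal D_X$, tensored with monomials $t^b\partial_t^{b'}$ such that $a\cdot(b-b')\ge\gamma-c$. By (1.3.2),
$$|t^b\partial_t^{b'}|^2=\lambda^{-a\cdot(b-b')}\,|t'^{\,b}\partial_{t'}^{b'}|^2\le C\lambda^{c-\gamma}.$$
So the assertion follows from (3.6.1). ∎

**5.3. Proof of Theorem (0.1)(i).** Choose $\gamma>\alpha+2c$. By (2.1)(b), $u$ is the sum of a section of $V^\gamma M_f$ and finitely many terms $(s-\beta)^ju'$ with
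$$\alpha\le\beta<\gamma,\qquad u'\in\Gamma(V^\beta M_f),\qquad(s-\beta)^{p+1}u'\in\Gamma(V^\gamma M_f),\qquad0\le j\le p,$$
where $p-2j\le\ell$ if $\beta=\alpha$.

Assume first that $\nu$ is large enough for all these sections. The section of $V^\gamma M_f$ and the terms with $\beta\ge\gamma-c$ have squared norm $O(\lambda^{2c-\gamma})$ by (5.2). They are negligible.

If $\beta<\gamma-c$, then $\lambda^\beta\|(s-\beta)^{p+1}u'\|_\lambda^2=O(\lambda^{\beta+c-\gamma})$ decays exponentially in $y$. So (4.3) applies to the flow (5.1.1), and gives
$$\|(s-\beta)^ju'\|_\lambda^2=O(\lambda^{-\beta}y^{p-2j}).$$
Only the terms with $\beta=\alpha$ and $p-2j=\ell$ contribute to the limit of $\lambda^\alpha y^{-\ell}\|u\|_\lambda^2$. Their inner products, multiplied by $\lambda^\alpha y^{-\ell}$, converge by (4.3). This proves the convergence for large $\nu$.

For arbitrary $\nu>2k$, apply this result to a slightly larger ball with a large exponent. The boundedness then follows from (3.6.2). ∎

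**5.4. Proof of Theorem (0.1)(ii).** Suppose that the germ of $u$ at some $x_1\in B$ is not in $V^\alpha_{\ell-1}$. We must show that
$$\|u\|_\lambda^2\ge C^{-1}\lambda^{-\alpha}(\log\lambda)^\ell\quad\text{for large }\lambda.\tag{5.4.1}$$
The germ has either order less than $\alpha$, or order $\alpha$ and weight at least $\ell$. Replacing $(\alpha,\ell)$ by its exact order and weight only strengthens (5.4.1). So we may assume that the germ lies in $V^\alpha_\ell\setminus V^\alpha_{\ell-1}$. By (3.6.2), we may also replace $B$ by a small ball centered at $x_1$, and take $\nu$ as large as we like.

Let $\beta\in(0,1]\cap(\alpha+\mathbb Z)$, and let $\xi$ be the section (2.2.1). Its class has exact weight $\ell$ at $(x_1,f(x_1))$. The pairing (2.3.1) is conjugate linear over $\mathcal O_Y$ in its second argument. So by (2.2.2) and Sabbah's theorem, there are $\alpha'\in\alpha+\mathbb Z$ and a germ $v\in V^{\alpha'}_{-\ell}$ such that $\xi$ has a nonzero germ of pairing with $\xi'=z^{\beta-\alpha'+|a|-1}\tilde v$.

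Shrink $B$ so that $u\in\Gamma(V^\alpha_\ell)$, $v\in\Gamma(V^{\alpha'}_{-\ell})$, and $(s-\alpha)^{p+1}u\in\Gamma(V^{>\alpha}M_f)$ for some $p$. Choose a test function $\phi$ on $B\times\mathbb C^r$ for which the residue (2.3.1) is nonzero. For any section $u'$ put
$$I_{u'}(\rho)=\int_{|z|=\rho}|z|^{-2\alpha}\,\bar z^{\,\alpha-\alpha'}\,\langle S(u',v),\phi(x,z^{-a}t)\rangle\,d\arg z .$$
For $\mathrm{Re}\,\tau\gg0$, the definition of the pull-back of a distribution gives
$$\bigl\langle\widetilde S(\xi,\xi'),|z|^{2\tau}\chi\phi\bigr\rangle=\int_0^\infty\rho^{2(\tau+\beta)}\chi(\rho)\,I_u(\rho)\,\frac{d\rho}\rho .\tag{5.4.2}$$
With $\lambda=\rho^{-2}$, we have by (3.6.3)
$$|I_{u'}(\rho)|\le C\lambda^{(\alpha+\alpha')/2}\|u'\|_\lambda\|v\|_\lambda .\tag{5.4.3}$$

The operators $z\partial_z$ and $s^t$ act in the same way on $\phi(x,z^{-a}t)$. Hence $\frac12\rho\partial_\rho I_{u'}=I_{(s-\alpha)u'}$. By (5.4.3) and part (i), we get $(\rho\partial_\rho)^{p+1}I_u=O(\rho^\varepsilon)$ for some $\varepsilon>0$. Integrating $p+1$ times,
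$$I_u(\rho)=P(\log\rho)+O(\rho^\varepsilon)$$
with a polynomial $P$. If $P$ were zero, (5.4.2) would be holomorphic at $\tau=-\beta$, contrary to the choice of $\phi$. So $|I_u(\rho)|$ is bounded below by a positive constant for small $\rho$.

By part (i), $\|v\|_\lambda^2=O(\lambda^{-\alpha'}(\log\lambda)^{-\ell})$. Substituting this in (5.4.3) with $u'=u$, we obtain (5.4.1). ∎

**5.5. Remarks.** (i) The norm in (0.1) cannot be replaced by $|Q_\lambda(u,u)|^{1/2}$. Let $M=\mathcal O_{\mathbb C^2}$, $f=x_1x_2$, $a_1=1$, $x_0=0$ and $u_0=1\otimes1$. Then
$$Q_\lambda(u_0,u_0)=\lambda^{-1}(c_1\log\lambda+c_2)+O(\lambda^{-2}\log\lambda),\qquad c_1>0,$$
and this expansion can be differentiated. So $u_0$ has order $1$ and weight $1$, and $u=(s-1)u_0$ has order $1$ and weight $-1$. Hence $\|u\|_\lambda^2\asymp(\lambda\log\lambda)^{-1}$. On the other hand,
$$Q_\lambda(u,u)=(\partial_y+1)^2Q_\lambda(u_0,u_0)=O(\lambda^{-2}\log\lambda).$$

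(ii) By (0.2), the integral $\int_1^\infty\|u\|_\lambda^2\lambda^{\alpha-1}d\lambda$ at the critical exponent converges for small balls if and only if $u\in V^\alpha_{-2}$. The same weight $-2$ occurs in S. Zucker's description [27] of square integrable $1$-forms on a punctured disk.
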